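\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Absolute continuity of $p$-harmonic measure]{On the absolute continuity of $p$-harmonic measure for rough coefficients and low dimensional boundaries}
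\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary measures of positive solutions to equations of $p$-Laplace type with measurable coefficients, $1<p<\infty$. We prove a relative entropy estimate for these measures that is valid in every open set. It extends the Fefferman--Kenig--Pipher perturbation theorem to all $p$. It also shows that $p$-harmonic measure is $A_\infty$ with respect to Hausdorff measure on every uniformly rectifiable set of dimension $k\le d-2$ in $\bR^d$, in the full range $p>d-k$. For linear equations, it gives the stability of the weak-$A_\infty$ property under large Carleson perturbations, with no connectivity assumption.
\end{abstract}

\keywords{$p$-harmonic measure; Carleson perturbations; $A_\infty$ weights; uniform rectifiability; relative entropy}

\maketitle

\section{Introduction}
\subsection{Settings}
Let $d\ge2$, $p\in(1,\infty)$ and $p'=p/(p-1)$. Let $\Omega\subsetneq\bR^d$ be open and put $\delta(x)=\dist(x,\partial\Omega)$. We consider maps $\cA:\bR^d\times\bR^d\to\bR^d$, measurable in the first variable, such that
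\begin{equation}\label{struct}
\begin{split}
(\cA(x,\xi)-\cA(x,\zeta))\cdot(\xi-\zeta)&\ge\nu(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\\
|\cA(x,\xi)-\cA(x,\zeta)|&\le\nu^{-1}(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|,\\
\cA(x,s\xi)&=|s|^{p-2}s\,\cA(x,\xi)
\end{split}
\end{equation}
for a fixed $\nu\in(0,1)$ and all $x,\xi,\zeta\in\bR^d$, $s\in\bR$. The model is $\cA=|\xi|^{p-2}\xi$. For $p=2$, every real, bounded, uniformly elliptic matrix is allowed. Our object is a positive solution of
\begin{equation}\label{main-eqn}
\dv\cA(x,Du)=0\quad\text{in }\Omega\cap O,\qquad u=0\quad\text{on }\partial\Omega\cap O,
\end{equation}
where $O\subset\bR^d$ is open. When $u$ is extended by zero, $\mu=\dv\cA(x,Du)$ is a nonnegative measure on $\partial\Omega\cap O$. For the model equation it is the $p$-harmonic measure associated with $u$. For a linear equation and a Green function, it is the elliptic measure.

We want to know when $\mu$ is absolutely continuous with respect to Hausdorff measure, or with respect to the measure of another operator. Let $v>0$ be any function vanishing on the boundary, and let $P$ be any divergence free field in $\Omega$ with boundary flux $\sigma\ge0$. Our main estimate (Theorem \ref{thm-entropy}) has the form
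\begin{equation}\label{intro-est}
\int_{\partial\Omega}\log\frac{d\sigma}{d\mu}\,d\sigma\le N\int_\Omega\frac{\cD}{v}\,dx+\text{localization terms},
\end{equation}
where $\cD$ is a quadratic measure of the difference $P-\cA(x,Dv)$. It requires nothing of $\partial\Omega$, no continuity of the coefficients, and no lower bound on $|Du|$. All the other results of the paper come from suitable choices of $(v,P)$.

\subsection{Motivations and relevant literature}
The elliptic measure of a linear operator can be singular even in a half space \cite{CFK}. After the work of Fabes, Jerison and Kenig \cite{FJK} and of Dahlberg \cite{Da}, Fefferman, Kenig and Pipher \cite{FKP} proved that the $A_\infty$ property survives every perturbation of the coefficients satisfying a quadratic Carleson condition, and that this condition is optimal. Kenig and Pipher \cite{KP} proved $A_\infty$ under a Carleson condition on the gradient of the coefficients. The perturbation theorem is now known in uniform domains with thick complement \cite{AHMT,FP}. Without connectivity, Cao, Hidalgo-Palencia and Martell \cite{CHM} proved the stability of Carleson measure estimates for bounded solutions, which is a weaker property than weak-$A_\infty$.

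For $p\ne2$, Lewis and Nystr\"om proved that $p$-harmonic measure is $A_\infty$ in Lipschitz domains and in nontangentially accessible domains with Ahlfors regular boundary \cite{LN07,LN12}. A converse is in \cite{HLMN}, a counterexample without Ahlfors regularity is in \cite{Ak}, and H\"older continuous coefficients are studied in \cite{ALN}. The linear perturbation proofs rest on representation formulas, while the nonlinear theory uses regularity of the coefficients. To our knowledge, no analogue of \cite{FKP} or \cite{KP} has been available for $p\ne2$.

A second question concerns boundaries of dimension $k\le d-2$. The Laplacian does not see such sets, but the $p$-Laplacian does when $p>d-k$. Lewis and Nystr\"om \cite{LN18} developed this theory for Reifenberg flat sets. David, Feneuil and Mayboroda \cite{DFM} introduced linear degenerate operators instead, and $A_\infty$ on uniformly rectifiable sets was proved for those operators in \cite{DM,Fe}. We know of no such theorem for the $p$-Laplacian itself. Hara \cite{Ha} has recently proved the boundary Harnack principle for $p$-harmonic functions in uniform domains. That principle compares two solutions of one equation, so it does not answer either question, and we do not use it.

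Our method comes from a paper of Phan and Tran \cite[Lemma 4.3]{PT} on degenerate parabolic equations in a half space. They test the equation with $(x_d+\epsilon)^{-1}u$ and find a hidden estimate for $\int x_d|D(u/x_d)|^2$. Their structural hypothesis, that the coefficients $a_{id}$ are constant, makes the flux of the function $x_d$ divergence free. We keep this mechanism, with $v$ in place of $x_d$ and $P$ in place of its flux, and test with functions of
\[
w=\frac{u+\tau g}{v+\tau},\qquad\tau>0 .
\]
The new element is the arbitrary smooth function $g$. It is the boundary value of $w$ for every $\tau$, while $Dg$ disappears from the estimate as $\tau\to0$. Optimizing over $g$ produces the entropy in \eqref{intro-est}.

Several related ideas should be credited. For linear equations, Carleson estimates for the quotient of a Green function by a distance are studied in \cite{DLM,FLM}. The Newtonian field of Section \ref{sec-ur} was used by Feneuil \cite{Fe}, and the treatment of regularized distances there follows \cite{DEM,DM,Fe}. For the Laplacian, $\frac14\int|P-Dv|^2/v$ is the familiar Girsanov, or Donsker--Varadhan, cost of a diffusion with occupation density $v$ and current $-P$. Thus \eqref{intro-est} may be read as a nonlinear version of that entropy bound.

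Section \ref{sec-results} contains the definitions and the statements. The entropy estimate is proved in Section \ref{sec-entropy} and applied to perturbations in Section \ref{sec-pert}. Section \ref{sec-ur} treats boundaries of higher codimension, and Section \ref{sec-linear} treats linear equations without connectivity. Two auxiliary lemmas are proved in the appendices.

\section{Functional spaces and statements of main results}\label{sec-results}
\subsection{Functional spaces and definition of weak solutions}
Let $\sW(\Omega,O)$ be the set of functions $v$ on $\Omega\cap O$ such that $\phi v$ is bounded and belongs to $W^{1,p}_0(\Omega\cap O)$ for all $\phi\in C_0^\infty(O)$. We extend such functions by zero to $O$. Operators satisfying \eqref{struct} belong to the class studied in \cite{HKM}. We use from there the continuity of solutions, the comparison principle, and the Harnack and Caccioppoli inequalities.

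\begin{definition}
A \emph{positive solution} of \eqref{main-eqn} is a function $u\in\sW(\Omega,O)$, positive and continuous in $\Omega\cap O$, such that $\int\cA(x,Du)\cdot D\phi\,dx=0$ for all $\phi\in C_0^\infty(\Omega\cap O)$.
\end{definition}

Testing with $\phi\min\{u/\tau,1\}$, where $0\le\phi\in C_0^\infty(O)$, and letting $\tau\to0$ shows that $u$ is a subsolution in $O$. Hence there is a nonnegative Radon measure $\mu$ on $\partial\Omega\cap O$, the \emph{measure of $u$}, with
\[
-\int\cA(x,Du)\cdot D\phi\,dx=\int\phi\,d\mu,\qquad\phi\in C_0^\infty(O).
\]

\begin{definition}
A \emph{comparison pair} $(v,P)$ with \emph{flux} $\sigma$ consists of a function $v\in\sW(\Omega,O)$, positive a.e.\ in $\Omega\cap O$, and a field $P\in L_{p',\mathrm{loc}}(O)^d$ vanishing outside $\Omega$, such that $\dv P=\sigma$ in $O$. Here $\sigma$ is a nonnegative Radon measure on $\partial\Omega\cap O$. The \emph{defect} of the pair with respect to $\cA$ is
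\[
\cD=\big(|Dv|^{p-1}+|E|\big)^{p'-2}|E|^2,\qquad E=P-\cA(x,Dv),
\]
with $\cD=0$ where $E=0$.
\end{definition}

\subsection{Notations and statement of main results}
We write $B_r(z)$ for an open ball and $sB$ for the concentric dilate of a ball $B$. The letter $N$ denotes a positive constant that may change from line to line, and $a\approx b$ means $a/N\le b\le Na$. The basic result is the following.

\begin{theorem}\label{thm-entropy}
Let $\Omega$ and $O$ be arbitrary open sets and assume \eqref{struct}. Let $u$ be a positive solution of \eqref{main-eqn} with measure $\mu$, and let $(v,P)$ be a comparison pair with flux $\sigma$. For $\varphi\in C_0^\infty(O)$ with $0\le\varphi\le1$, put
\[
\cR=\int_\Omega\Big[v^{p-1}|D\varphi|^p+\Big(|Dv|^{p-1}+|P|\,\Big|\log\frac uv\Big|\Big)|D\varphi|\Big]dx .
\]
There is $N=N(p,\nu)$ such that every bounded Borel function $f$ satisfies
\begin{equation}\label{dual-est}
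\int\varphi^pf\,d\sigma-\int\varphi^pe^f\,d\mu\le I:=N\int_\Omega\varphi^p\frac{\cD}{v}\,dx+N\cR .
\end{equation}
If $I<\infty$, then $\sigma\ll\mu$ on $\{\varphi>0\}$ and
\begin{equation}\label{entropy-est}
\int\varphi^p\log\frac{d\sigma}{d\mu}\,d\sigma\le\int\varphi^p\,d\sigma+I .
\end{equation}
\end{theorem}

The scale invariant consequences need some terminology. A domain $\Omega$ is \emph{$\kappa$-uniform} if any $x,y\in\Omega$ are joined by a curve in $\Omega$ of length at most $\kappa|x-y|$, each point $z$ of which is within arc length $\kappa\delta(z)$ of an endpoint. Its complement is \emph{$p$-thick} if
\[
\mathrm{cap}_p\big(\overline{B_r(z)}\setminus\Omega,B_{2r}(z)\big)\ge\kappa^{-1}r^{d-p},\qquad z\in\partial\Omega,\ 0<r<\diam\Omega .
\]
A ball $B=B_r(z)$ is \emph{admissible} if $z\in\partial\Omega$, $r<\diam\Omega$ and $20\kappa B\subset O$.

\begin{definition}
Let $\sigma$ be doubling on admissible balls. We write $\mu\in A_\infty(\sigma)$ with constant $N$ if, for all admissible $B$ and all Borel sets $F\subset B$,
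\begin{equation}\label{Ainf}
0<\mu(2B)\le N\mu(B),\qquad\frac{\sigma(F)}{\sigma(B)}\le\frac{N}{\log\big(e\mu(B)/\mu(F)\big)} .
\end{equation}
The last quotient is understood to be zero if $\mu(F)=0$.
\end{definition}

For doubling measures this is one of the standard equivalent forms of the $A_\infty$ condition \cite{CF,ST}. It implies that $\mu$ and $\sigma$ are mutually absolutely continuous, and that $d\mu/d\sigma$ satisfies a local reverse H\"older inequality.

Given two operators $\cA_0,\cA_1$, we set
\begin{equation}\label{def-eps}
\ve(x)=\sup_{|\xi|=1}|\cA_1(x,\xi)-\cA_0(x,\xi)| .
\end{equation}

\begin{theorem}\label{thm-pert}
For $j=0,1$, let $\cA_j$ satisfy \eqref{struct}, and let $u_j$ be a positive solution of \eqref{main-eqn} for $\cA_j$, with measure $\mu_j$.
\begin{itemize}
\item[(i)] Let $\Omega$ be any bounded open set and $O\supset\partial\Omega$. If $\ve^2|Du_0|^p/u_0$ is integrable in $\Omega\cap\{\delta<\delta_0\}$ for some $\delta_0>0$, then $\mu_0\ll\mu_1$ and $\log(d\mu_0/d\mu_1)\in L_1(\mu_0)$.
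\item[(ii)] Let $\Omega$ be $\kappa$-uniform with $p$-thick complement, and suppose that
\begin{equation}\label{fkp}
\int_{\Omega\cap2B}\ve^2\,\frac{|Du_0|^p}{u_0}\,dx\le M\mu_0(B)\qquad\text{for all admissible }B .
\end{equation}
Then $\mu_1\in A_\infty(\mu_0)$ with constant $N(d,p,\nu,\kappa,M)$.
\end{itemize}
\end{theorem}

A closed set $\Gamma$ is \emph{$k$-regular} if $\cH^k(\Gamma\cap B_r(z))\approx r^k$ for $z\in\Gamma$ and $0<r<\diam\Gamma$. It is \emph{uniformly rectifiable} if, in addition, a fixed fraction of each $\Gamma\cap B_r(z)$ lies in the image of a ball of radius $r$ in $\bR^k$ under a map with uniformly bounded Lipschitz constant. When $k\le d-2$, the complement of an unbounded $k$-regular set is a uniform domain; see \cite{DFM}.

\begin{theorem}\label{thm-ur}
Let $1\le k\le d-2$ and $p>d-k$. Let $\Gamma\subset\bR^d$ be an unbounded uniformly rectifiable set of dimension $k$, and $\Omega=\bR^d\setminus\Gamma$. Let $\cA$ be the $p$-Laplacian or, more generally, an operator satisfying \eqref{struct} and
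\begin{equation}\label{ur-carl}
\int_{B_r(z)}\ve^2\delta^{k-d}\,dx\le Mr^k\quad(z\in\Gamma,\ r>0),\qquad\ve(x)=\sup_{|\xi|=1}|\cA(x,\xi)-\xi| .
\end{equation}
Then the measure of every positive solution of \eqref{main-eqn} belongs to $A_\infty(\cH^k|_\Gamma)$. The constant depends only on $d,k,p,\nu,M$ and the uniform rectifiability constants.
\end{theorem}

The next statement is a nonlinear Kenig--Pipher theorem. Only the vector $\cA(x,e_d)$, which corresponds to the column $(a_{id})$ in \cite{PT}, needs to be regular.

\begin{theorem}\label{thm-dkp}
Let $\Omega=\bR^d_+$ and assume \eqref{struct}. Suppose that $b(x)=\cA(x,e_d)$ is locally Lipschitz in $\bR^d_+$, that $x_d|Db|\le M$, and that
\[
\int_{\bR^d_+\cap B_r(z)}x_d|Db|^2\,dx\le Mr^{d-1}\qquad(z\in\partial\bR^d_+,\ r>0).
\]
Then the measure of every positive solution of \eqref{main-eqn} belongs to $A_\infty(dx')$, with constant $N(d,p,\nu,M)$.
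\end{theorem}

Now let $p=2$, and let $\omega^x$ be the elliptic measure of $-\dv(AD\,\cdot)$ in a bounded open set $\Omega$ with $(d-1)$-regular boundary. Put $\sigma=\cH^{d-1}|_{\partial\Omega}$. One says that $\omega$ is \emph{weak-$A_\infty$} if there are $M,\theta>0$ such that
\begin{equation}\label{weakA}
\omega^x(F)\le M\big(\sigma(F)/\sigma(B)\big)^\theta\omega^x(2B)
\end{equation}
for all $B=B_r(z)$ with $z\in\partial\Omega$ and $r<\diam\Omega$, all $x\in\Omega\setminus4B$, and all Borel sets $F\subset B\cap\partial\Omega$.

\begin{theorem}\label{thm-linear}
Let $d\ge3$, and let $\Omega$ be a bounded open set with $(d-1)$-regular boundary. Assume that every ball $B_r(z)$ as above contains a ball in $\Omega$ of comparable radius. Let $A_0,A_1$ be real, bounded, uniformly elliptic matrices, not necessarily symmetric, and put $\ve_*(y)=\|A_1-A_0\|_{L_\infty(B_{\delta(y)/2}(y))}$. Suppose that
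\[
\int_{\Omega\cap B_r(z)}\ve_*^2\,\delta^{-1}\,dy\le Mr^{d-1}\qquad(z\in\partial\Omega,\ r>0).
\]
If the elliptic measure of $A_0$ is weak-$A_\infty$, then so is that of $A_1$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] No smallness of $M$ is assumed in any of these theorems.
\item[(ii)] By the Harnack and Caccioppoli inequalities, \eqref{fkp} follows from the corresponding Carleson condition on $\ve_*^2u_0^{p-1}\delta^{-p}$, where $\ve_*$ is the supremum of $\ve$ over Whitney balls. For $p=2$ this is the condition of \cite{FKP}.
\item[(iii)] The range of $p$ in Theorem \ref{thm-ur} is optimal, since $\Gamma$ has zero $p$-capacity when $p\le d-k$. A bounded $\Gamma$ is handled by adding a $k$-plane at distance $\diam\Gamma$ from it. We do not address the converse of Theorem \ref{thm-ur}.
\end{itemize}
\end{remark}

We end with a concrete case of Theorem \ref{thm-pert} (i). A bounded domain is a \emph{John domain} if each of its points $x$ is joined to a fixed center by a curve along which $\delta$ is at least a fixed multiple of the arc length from $x$.

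\begin{corollary}\label{cor-dini}
In Theorem \ref{thm-pert} \textup{(i)}, let $\Omega$ be a John domain. Replace the integrability hypothesis by $\ve\le\varpi(\delta)$, where $\varpi$ is nondecreasing and $\int_0^1\varpi(t)^2\,dt/t<\infty$. Then $\mu_0$ and $\mu_1$ are mutually absolutely continuous.
\end{corollary}

\section{The entropy estimate}\label{sec-entropy}
We first record a form of Young's inequality. For $\xi,\zeta\in\bR^d$, let $S(\xi,\zeta)=(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2$, with $S(0,0)=0$.

\begin{lemma}\label{young}
There is $N=N(p,\nu)$ such that, for all $\xi,\zeta,E\in\bR^d$,
\begin{align}
|E|\,|\xi-\zeta|&\le\tfrac\nu2S(\xi,\zeta)+N\big(|\zeta|^{p-1}+|E|\big)^{p'-2}|E|^2,\label{young1}\\
|\xi|^{p-1}&\le N\big(S(\xi,\zeta)^{1/p'}+|\zeta|^{p-1}\big).\label{young2}
\end{align}
\end{lemma}

\begin{proof}
Put $a=|\zeta|$, $s=|\xi-\zeta|$ and $t=|E|$, so that $|\xi|+|\zeta|\approx a+s$. For \eqref{young1} we may assume that $s,t>0$ and $(a+s)^{p-2}s\le Nt$, as otherwise the first term on the right suffices. It is then enough to show that $s\le Nq$, where $q=(a^{p-1}+t)^{p'-2}t$.

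If $s\le a$ and $t\le a^{p-1}$, then $s\le Na^{2-p}t\le Nq$. In the remaining cases $a^{p-1}+s^{p-1}\le Nt$, so $q\approx t^{p'-1}\ge s/N$. Finally, \eqref{young2} is clear if $|\xi|\le2|\zeta|$, and otherwise $S(\xi,\zeta)\approx|\xi|^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-entropy}]
We may assume that $I<\infty$. Since $I$ does not depend on $f$, it suffices to prove \eqref{dual-est} for smooth $f$. Indeed, on $\spt\varphi$ a bounded Borel function is a bounded $(\sigma+\mu)$-a.e.\ limit of smooth functions. Let $\eta=\varphi^p$ and, for $\tau\in(0,1)$,
\[
g=e^{-f/(p-1)},\qquad w=\frac{u+\tau g}{v+\tau},\qquad h=(p-1)\log w .
\]

\smallskip\noindent
{\bf Step 1: an identity.} The function $w$ belongs to $W^{1,p}_{\mathrm{loc}}(O)$ and lies between two positive constants on $\spt\varphi$. Moreover, $w-g=(u-gv)/(v+\tau)$. Hence, for each smooth $\Phi$ on $(0,\infty)$, the $W^{1,p}$ function $\eta(\Phi(w)-\Phi(g))$ is bounded in absolute value by a multiple of $\varphi(u+v)$. It therefore belongs to $W^{1,p}_0(\Omega\cap O)$.

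Both $\cA(x,Du)$ and $P$ are divergence free in $\Omega\cap O$. So $\eta\Phi(w)$ may be replaced by the $C^1_0(O)$ function $\eta\Phi(g)$ when it is used as a test function. The choices $\Phi(s)=s^{1-p}$ and $\Phi(s)=(p-1)\log s$ give
\[
\int_\Omega\cA(x,Du)\cdot D(\eta e^{-h})\,dx=-\int\eta e^f\,d\mu,\qquad
\int_\Omega P\cdot D(\eta h)\,dx=\int\eta f\,d\sigma .
\]
Put $\xi=Du/w$. By homogeneity, $e^{-h}\cA(x,Du)=\cA(x,\xi)$. Adding the two equalities, we get
\begin{equation}\label{identity}
\begin{split}
\int\eta f\,d\sigma-\int\eta e^f\,d\mu
={}&-\int_\Omega\eta\,(\cA(x,\xi)-P)\cdot Dh\,dx\\
&+\int_\Omega(\cA(x,\xi)+hP)\cdot D\eta\,dx .
\end{split}
\end{equation}

\smallskip\noindent
{\bf Step 2: the hidden energy.} Differentiation gives
\[
\frac{Dh}{p-1}=\frac{\xi-Dv}{v+\tau}+Z,\qquad Z=\frac{\tau Dg}{u+\tau g}.
\]
Write $S=S(\xi,Dv)$. As $P=\cA(x,Dv)+E$, it follows from \eqref{struct} and \eqref{young1} that
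\[
(\cA(x,\xi)-P)\cdot(\xi-Dv)\ge\tfrac\nu2S-N\cD .
\]
By \eqref{young2}, Young's inequality and $|D\eta|=p\varphi^{p-1}|D\varphi|$, we also have
\[
\begin{split}
|\cA(x,\xi)|\big((p-1)\eta|Z|+|D\eta|\big)\le{}&\frac{(p-1)\nu}{2}\,\frac{\eta S}{v+\tau}+N(v+\tau)^{p-1}\big(\eta|Z|^p+|D\varphi|^p\big)\\
&+N|Dv|^{p-1}\big(\eta|Z|+|D\varphi|\big).
\end{split}
\]
We insert these two estimates into \eqref{identity}. The integrals of $\eta S/(v+\tau)$ are finite and cancel. Thus the left side of \eqref{identity} is at most
\begin{equation}\label{pre-limit}
\begin{split}
&N\int_\Omega\eta\frac{\cD}{v}\,dx+N\int_\Omega\Big[(v+\tau)^{p-1}|D\varphi|^p+\big(|Dv|^{p-1}+|h||P|\big)|D\varphi|\Big]dx\\
&\qquad+N\int_\Omega\eta\Big[(v+\tau)^{p-1}|Z|^p+\big(|Dv|^{p-1}+|P|\big)|Z|\Big]dx .
\end{split}
\end{equation}

\smallskip\noindent
{\bf Step 3: the limit $\tau\to0$.} We have $|Z|\le|Dg|/g$, and $Z\to0$ in $\Omega\cap O$ because $u>0$ there. So the last integral in \eqref{pre-limit} tends to zero. Next, $w$ lies between $u/v$ and $g$, whence
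\[
|h|\le(p-1)|\log(u/v)|+|f|,
\]
and $h\to(p-1)\log(u/v)$ a.e.\ in $\Omega\cap O$. Since $\cR<\infty$, dominated convergence yields \eqref{dual-est}.

If $\mu(F)=0$, we take $f=\lambda\chi_F$ and let $\lambda\to\infty$ to find $\int_F\eta\,d\sigma=0$. Hence $\sigma\ll\mu$ on $\{\varphi>0\}$. Taking for $f$ the truncation of $\log(d\sigma/d\mu)$ at the levels $\pm n$ and letting $n\to\infty$, we obtain \eqref{entropy-est}.
\end{proof}

We shall mostly use the case $f=\lambda\chi_F$ of \eqref{dual-est}. It gives
\begin{equation}\label{set-est}
\lambda\sigma(F)\le e^\lambda\mu(F)+\mu(\{\varphi>0\})+I\qquad\text{for }F\subset\{\varphi=1\},\ \lambda>0 .
\end{equation}

\section{Equations with Carleson type coefficients}\label{sec-pert}
\subsection{A criterion in uniform domains}
In this subsection $\Omega$ is $\kappa$-uniform. For each admissible ball $B=B_r(z)$ we fix a point $a_B\in\Omega\cap B$ with $\delta(a_B)\ge r/N(\kappa)$. The following estimates are of a standard type (compare \cite{KZ,LN07}). A proof in our setting is given in Appendix \ref{app-A}.

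\begin{lemma}\label{basic}
Let $u$ be a positive solution with measure $\mu$, let $B=B_r(z)$ be admissible, and put $m=u(a_B)$. Then, with $N=N(d,p,\nu,\kappa)$,
\begin{gather}
u\le Nm\quad\text{and}\quad|\log(u/m)|\le N\log(Nr/\delta)\quad\text{in }\Omega\cap4B,\label{b1}\\
\int_{\Omega\cap2B}|\log(r/\delta)|^p\,dx\le Nr^d,\label{b2}\\
\int_{3B}|Du|^p\,dx\le Nm^pr^{d-p},\qquad\mu(2B)\le Nm^{p-1}r^{d-p}.\label{b3}
\end{gather}
If the complement of $\Omega$ is $p$-thick, then also
\begin{equation}\label{b4}
m^{p-1}r^{d-p}\le N\mu(B).
\end{equation}
\end{lemma}

\begin{lemma}\label{criterion}
Let $(v,P)$ be a comparison pair with flux $\sigma$, and let $M\ge4$. Suppose that for every admissible $B=B_r(z)$ there is $m>0$ such that
\begin{gather}
v\le Mm\quad\text{and}\quad|\log(v/m)|\le M\log(Mr/\delta)\quad\text{in }\Omega\cap2B,\label{c1}\\
\int_{2B}\big(|Dv|^p+|P|^{p'}\big)dx\le Mm^pr^{d-p},\qquad m^{p-1}r^{d-p}\le M\sigma(B),\label{c2}\\
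\int_{\Omega\cap2B}\frac{\cD}{v}\,dx\le Mm^{p-1}r^{d-p}.\label{c3}
\end{gather}
Then the measure $\mu$ of every positive solution satisfies \eqref{Ainf}, with $N=N(d,p,\nu,\kappa,M)$.
\end{lemma}

\begin{proof}
Fix $B$. The conclusion does not change if $u$ is multiplied by a positive constant, so we assume $u(a_B)=m$. Choose $\varphi\in C_0^\infty(2B)$ with $0\le\varphi\le1$, $\varphi=1$ on $B$ and $|D\varphi|\le2/r$. By \eqref{b1}, \eqref{b2} and \eqref{c1},
\[
\|\log(u/v)\|_{L_p(\Omega\cap2B)}\le Nr^{d/p}.
\]
H\"older's inequality, \eqref{c1} and \eqref{c2} then give $\cR\le Nm^{p-1}r^{d-p}$. Together with \eqref{b3} and \eqref{c3}, this shows that
\[
\mu(2B)+I\le Nm^{p-1}r^{d-p}\le N\sigma(B).
\]
Let $F\subset B$. If $\mu(F)=0$, then $\sigma(F)=0$ by Theorem \ref{thm-entropy}; in particular $\mu(B)>0$. Otherwise we use \eqref{set-est} with $e^\lambda=e\mu(2B)/\mu(F)$ and obtain
\[
\sigma(F)\log\frac{e\mu(2B)}{\mu(F)}\le N\sigma(B).
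\]
This implies the second inequality in \eqref{Ainf}. The choice $F=B$ gives the first.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-pert}, Corollary \ref{cor-dini} and Theorem \ref{thm-dkp}}

\begin{proof}[Proof of Theorem \ref{thm-pert}]
Take $\cA=\cA_1$, $u=u_1$ and $(v,P)=(u_0,\cA_0(x,Du_0))$. This pair has flux $\mu_0$. Since $|E|\le\ve|Du_0|^{p-1}$ and $\ve\le2/\nu$, we have
\begin{equation}\label{defect-pert}
\cD\le N\ve^2|Du_0|^p .
\end{equation}

For (i), choose $\varphi\in C_0^\infty(O\cap\{\delta<\delta_0\})$ with $0\le\varphi\le1$ and $\varphi=1$ near $\partial\Omega$. The set $\Omega\cap\spt D\varphi$ is a compact subset of $\Omega\cap O$, and $u_0,u_1$ are continuous and positive on it. Hence $\cR<\infty$, and Theorem \ref{thm-entropy} applies. The negative part of $\log(d\mu_0/d\mu_1)$ is in $L_1(\mu_0)$ because $t|\log t|$ is bounded on $(0,1)$ and $\mu_1$ is finite.

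For (ii), we apply Lemma \ref{basic} to $u_0$. It shows that $\mu_0$ is doubling and that \eqref{c1} and \eqref{c2} hold with $m=u_0(a_B)$. Condition \eqref{c3} follows from \eqref{defect-pert}, \eqref{fkp} and \eqref{b3}. Lemma \ref{criterion} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dini}]
Constants here may depend on $\Omega$, $O$ and $u_0$. Fix $\delta_0>0$, smaller than the distance from the John center to $\partial\Omega$, such that $\{\delta\le4\delta_0\}\subset O$. Let $\varphi$ be as in the preceding proof. We follow a John curve from $x\in\Omega\cap\spt\varphi$ until it meets the compact set $\Omega\cap\{\delta=\delta_0\}$. Harnack's inequality along the curve gives $\delta(x)\le Nu_0(x)^\beta$ for some $\beta>0$.

Testing the equation with $\varphi^p\min\{u_0,s\}$ gives
\[
\int_{\{u_0\le s\}}\varphi^p|Du_0|^p\,dx\le Ns .
\]
The function $u_0$ is bounded on $\spt\varphi$. Summing over the sets $\{2^{-j-1}<u_0\le2^{-j}\}$, we therefore find
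\[
\int_\Omega\varphi^p\ve^2\frac{|Du_0|^p}{u_0}\,dx\le N+N\sum_{j\ge0}\min\{1,\varpi(N2^{-j\beta})^2\}<\infty .
\]
So $\mu_0\ll\mu_1$. The hypotheses are symmetric in the two operators, and thus $\mu_1\ll\mu_0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dkp}]
Write $b=(b',b_d)$. By \eqref{struct}, $b_d\ge\nu$ and $|b|\le\nu^{-1}$. In $\bR^d_+$ we define
\[
q=b_d^{-1/(p-1)},\quad c=b'/b_d,\quad v=x_dq,\quad P=\big(D_d(x_dc),\,1-\dv_{x'}(x_dc)\big).
\]
The zero extensions of $v$ and $x_dc$ are Lipschitz in $\bR^d$. Since distributional derivatives commute, the zero extension of $P$ has divergence $D_d\chi_{\{x_d>0\}}$. So $(v,P)$ is a comparison pair whose flux is $dx'$ on $\partial\bR^d_+$. As $v\approx x_d$ and $Dv,P$ are bounded, \eqref{c1} and \eqref{c2} hold with $m=r$.

By homogeneity, $\cA(x,qe_d)=(c,1)$. Also,
\[
|Dv-qe_d|+|P-(c,1)|\le Nx_d|Db| .
\]
Where $x_d|Db|$ is below a suitable small constant, we get $|Dv|\approx1$ and, by \eqref{struct}, $|E|\le Nx_d|Db|$. Elsewhere we use $\cD\le(|Dv|^{p-1}+|E|)^{p'}\le N$. In both cases $\cD/v\le Nx_d|Db|^2$. This gives \eqref{c3}, and Lemma \ref{criterion} applies.
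\end{proof}

\section{Boundaries of higher codimension}\label{sec-ur}
Let $\Gamma$, $k$ and $p$ be as in Theorem \ref{thm-ur}, and put $\sigma=\cH^k|_\Gamma$. Constants in this section may depend on all the data of that theorem.

\subsection{Approximation by flat measures}
A \emph{flat measure} is a measure $\theta\cH^k|_L$, where $\theta\ge0$ and $L$ is an affine $k$-plane. For $y\in\Gamma$ and $r>0$, define
\[
\varrho_{y,r}(\lambda,\lambda')=r^{-k-1}\sup_\phi\Big|\int\phi\,d(\lambda-\lambda')\Big|,\qquad
\alpha(y,r)=\inf_{\lambda\text{ flat}}\varrho_{y,r}(\sigma,\lambda),
\]
where the supremum is over $1$-Lipschitz functions vanishing outside $B_r(y)$. Clearly $\alpha\le N$. Uniform rectifiability enters only through Tolsa's theorem \cite{To}, in the continuous form used in \cite{DEM}:
\begin{equation}\label{tolsa}
\int_0^R\int_{\Gamma\cap B_R(z)}\alpha(y,r)^2\,d\sigma(y)\frac{dr}{r}\le NR^k\qquad(z\in\Gamma,\ R>0).
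\end{equation}
Estimates like the next lemma appear in \cite{DEM,DM,Fe}. We prove it in Appendix \ref{app-B}.

\begin{lemma}\label{flat}
There are $\epsilon_0>0$ and a nonnegative Borel function $\mathfrak a$ on $\Omega$ such that
\begin{equation}\label{a-carl}
\int_{B_r(z)}\mathfrak a^2\delta^{k-d}\,dx\le Nr^k\qquad(z\in\Gamma,\ r>0),
\end{equation}
and the following holds. If $\mathfrak a(x)<\epsilon_0$, there is a flat measure $\lambda=\theta\cH^k|_L$, with $\theta\approx1$ and $\dist(x,L)\approx\delta(x)$, such that
\begin{equation}\label{kernel}
|\cK*\sigma(x)-\cK*\lambda(x)|\le N(\cK)\,\mathfrak a(x)\,\delta(x)^{-s}
\end{equation}
for every $\cK\in C^\infty(\bR^d\setminus\{0\})$ that is homogeneous of degree $-k-s$ with $s\ge1$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm-ur}}
\begin{proof}
Let $\gamma=(p-d+k)/(p-1)\in(0,1)$, so that $(p-1)(\gamma-1)=k+1-d$. For $x\in\Omega$ and $s=1,2$, define
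\[
P(x)=\frac1{|\mathbb S^{d-1}|}\int\frac{x-y}{|x-y|^d}\,d\sigma(y),\qquad
R_s(x)=\int\frac{d\sigma(y)}{|x-y|^{k+s}},
\]
and
\[
v=c_*R_1^{\,\gamma+2/(p-1)}R_2^{\,-\gamma-1/(p-1)} .
\]
The integral defining $P$ converges absolutely because $k<d-1$.

To choose $c_*>0$, suppose for a moment that $\sigma$ is replaced by $\theta\cH^k|_L$, and let $\rho=\dist(\cdot,L)$. Symmetry and scaling give
\[
P=c_0\theta\rho^{k+1-d}D\rho,\qquad R_s=c_s\theta\rho^{-s},
\]
with positive constants depending only on $d$ and $k$. Hence $v$ is a constant multiple of $c_*\theta^{1/(p-1)}\rho^\gamma$. We fix $c_*=c_*(d,k,p)$ so that
\begin{equation}\label{flat-exact}
P=|Dv|^{p-2}Dv\qquad\text{for every flat measure with }\theta>0 .
\end{equation}

We return to $\sigma$. Its $k$-regularity gives $R_s\approx\delta^{-s}$ and $|DR_s|\le N\delta^{-s-1}$. Consequently,
\[
v\approx\delta^\gamma,\qquad|Dv|\le N\delta^{\gamma-1},\qquad|P|\le N\delta^{k+1-d}.
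\]
Regularity also gives $\int_{B_r(z)}\delta^{-t}\,dx\le N(t)r^{d-t}$ for $z\in\Gamma$ and $0\le t<d-k$. The condition $p>d-k$ says exactly that $p(1-\gamma)<d-k$. Therefore
\[
\int_{B_{2r}(z)}\big(|Dv|^p+|P|^{p'}\big)dx\le Nr^{d-p+p\gamma}.
\]
As $v$ extends continuously by zero to $\Gamma$, it belongs to $\sW(\Omega,O)$. By Fubini's theorem, $\dv P=\sigma$ in $\bR^d$. Thus $(v,P)$ is a comparison pair with flux $\sigma$. It satisfies \eqref{c1} and \eqref{c2} with $m=r^\gamma$, because $m^{p-1}r^{d-p}=r^k$.

We claim that
\begin{equation}\label{ur-defect}
\cD\le N(\mathfrak a^2+\ve^2)\,\delta^{p(\gamma-1)} .
\end{equation}
Fix $x\in\Omega$. By scaling we may assume $\delta(x)=1$. The bounds above give $\cD(x)\le N$. So we may also assume $\mathfrak a(x)<\epsilon_1$, where $\epsilon_1\le\epsilon_0$ is a small constant.

The quantities $P$, $R_1$, $R_2$, $DR_1$, $DR_2$ are convolutions of $\sigma$ with kernels covered by Lemma \ref{flat}. For $P$ the exponent is $s=d-1-k\ge1$. At $x$, they therefore differ by at most $N\mathfrak a(x)$ from the same quantities for the flat measure $\lambda$ of that lemma. Now $Dv$ is a Lipschitz function of $(R_1,R_2,DR_1,DR_2)$ on bounded sets where $R_1,R_2\approx1$, and $|Dv(x)|\approx1$ for $\lambda$. If $\epsilon_1$ is small, \eqref{flat-exact} then gives, for $\sigma$,
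\[
|Dv(x)|\approx1,\qquad\big|P-|Dv|^{p-2}Dv\big|(x)\le N\mathfrak a(x).
\]
Hence $|E(x)|\le N(\mathfrak a(x)+\ve(x))$, which proves \eqref{ur-defect}.

Since $p(\gamma-1)-\gamma=k-d$, we conclude that $\cD/v\le N(\mathfrak a^2+\ve^2)\delta^{k-d}$. Thus \eqref{c3} follows from \eqref{a-carl} and \eqref{ur-carl}, and Lemma \ref{criterion} gives the theorem.
\end{proof}

\section{Linear equations without connectivity}\label{sec-linear}
Let $\Omega$, $A_0$, $A_1$ be as in Theorem \ref{thm-linear}. Denote the Green functions by $G_j$ and the elliptic measures by $\omega_j^x$. For $x\in\Omega$, let $\hat x$ be a nearest boundary point and put $\Delta_x=B_{10\delta(x)}(\hat x)\cap\partial\Omega$. We use the following known facts, valid for both operators; see \cite{HL} and the references there.

\begin{itemize}
\item[(a)] $G(x,y)\le N|x-y|^{2-d}$, and the reverse inequality holds if $|x-y|\le\delta(x)/2$. In the component of $\Omega$ containing $x$, with $O=\bR^d\setminus\{x\}$, the function $G(x,\cdot)$ is a positive solution for $\cA=A^T\xi$, and its measure is $\omega^x$.
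\item[(b)] $\omega^x(\Delta_x)\ge1/N$. By (a), Harnack's inequality and the maximum principle, it follows that $G(x,y)\le N\delta(y)^{2-d}\omega^x(\Delta_y)$ if $|x-y|\ge\delta(y)/2$.
\item[(c)] There is $\beta>0$ with the following property. If $z\in\partial\Omega$, $R\le\diam\Omega$, and $0\le H\le1$ is a solution in $\Omega\cap B_R(z)$ vanishing continuously on $\partial\Omega\cap B_R(z)$, then $H(x)\le N(|x-z|/R)^\beta$.
\item[(d)] (Bennewitz and Lewis \cite{BL}; see \cite{HL} for general operators.) Suppose there are $c,\vartheta\in(0,1)$ such that $\omega^x(F)\ge c$ for all $x\in\Omega$ and all Borel sets $F\subset\Delta_x$ with $\sigma(F)\ge(1-\vartheta)\sigma(\Delta_x)$. Then $\omega$ is weak-$A_\infty$.
\end{itemize}

\begin{lemma}\label{green-sum}
Under the hypotheses of Theorem \ref{thm-linear}, with $\omega_0$ weak-$A_\infty$, we have for all $x\in\Omega$
\[
\int_{\Omega\setminus B_{\delta(x)/4}(x)}\ve_*(y)^2\,\frac{G_0(x,y)}{\delta(y)^2}\,dy\le N .
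\]
\end{lemma}

\begin{proof}
Let $d\mathfrak m=\ve_*^2\delta^{-1}dy$, which is a Carleson measure. For $j\ge-2$, put $R=2^j\delta(x)$ and
\[
\Omega_j=\{y\in\Omega:R\le|y-x|<2R\},\qquad H_j(\tilde x)=\int_{\Omega_j}\frac{G_0(\tilde x,y)}{\delta(y)}\,d\mathfrak m(y).
\]
We may assume $\Omega_j\ne\emptyset$. We claim that $H_j(\tilde x)\le N$ for $\tilde x\in\Omega\cap B_{R/2}(x)$.

Since $\mathfrak m(\Omega_j)\le NR^{d-1}$, fact (a) shows that the points with $\delta(y)\ge R/100$ contribute at most $N$. The other points are covered by at most $N$ balls $B'$ of radius $R/50$, centered on $\partial\Omega$ within distance $R/100$ of $\Omega_j$. We can choose the cover so that each such point $y$ lies in a ball $B'$ with $\Delta_y\subset6B'$. Note that $\tilde x\notin24B'$.

By \eqref{weakA}, the restriction of $\omega_0^{\tilde x}$ to $6B'$ has a density $K$ with $\|K\|_{L_q(\sigma)}\le NR^{-(d-1)/q'}$ for some $q>1$. By (b), for these points $y$,
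\[
\frac{G_0(\tilde x,y)}{\delta(y)}\le\frac{N}{\delta(y)^{d-1}}\int_{\Delta_y}K\,d\sigma .
\]
The nontangential maximal function of the right side, restricted to $y\in B'$, is at most $N\chi_{NB'}\mathcal MK$, where $\mathcal M$ is the Hardy--Littlewood operator of $\sigma$. Carleson's embedding inequality bounds the contribution of $B'$ by
\[
N\int_{NB'}\mathcal MK\,d\sigma\le NR^{(d-1)/q'}\|K\|_{L_q(\sigma)}\le N .
\]
This proves the claim.

In $\Omega\cap B_{R/2}(x)$, the function $H_j$ is an increasing limit of nonnegative solutions vanishing on $\partial\Omega$, obtained by restricting $\mathfrak m$ to compact sets. For $j\ge3$ we have $B_{R/4}(\hat x)\subset B_{R/2}(x)$, so (c) gives $H_j(x)\le N2^{-j\beta}$. Summation over $j\ge-2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-linear}]
Fix $x\in\Omega$. We apply Theorem \ref{thm-entropy} in the component containing $x$, with
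\[
\cA=A_1^T\xi,\qquad u=G_1(x,\cdot),\qquad v=G_0(x,\cdot),\qquad P=A_0^TDv .
\]
Choose $\varphi$ vanishing in $B_{\delta(x)/3}(x)$, equal to $1$ on $\overline\Omega\setminus B_{\delta(x)/2}(x)$, and with $|D\varphi|\le N/\delta(x)$. On $\Omega\cap\spt D\varphi$, fact (a) gives $u\approx v\approx\delta(x)^{2-d}$. Caccioppoli's inequality then yields $\cR\le N$.

Next, $\cD\le N|A_1-A_0|^2|Dv|^2$. We use the Harnack and Caccioppoli inequalities on a cover of $\Omega\cap\spt\varphi$ by balls $B_{\delta(y)/40}(y)$ of bounded overlap. They bound $\int\varphi^2\cD/v$ by a multiple of the integral in Lemma \ref{green-sum}. Thus $I\le N$, and \eqref{set-est} becomes
\begin{equation}\label{lin-set}
\lambda\,\omega_0^x(F)\le e^\lambda\omega_1^x(F)+N\qquad(F\subset\partial\Omega,\ \lambda>0),
\end{equation}
with $N$ independent of $x$.

Let $F\subset\Delta_x$ satisfy $\sigma(F)\ge(1-\vartheta)\sigma(\Delta_x)$. Covering $\Delta_x$ by at most $N$ boundary balls of radius $\delta(x)/5$ and using \eqref{weakA}, we get $\omega_0^x(\Delta_x\setminus F)\le N\vartheta^\theta$. By (b), we can fix $\vartheta$ so small that $\omega_0^x(F)\ge c_0$ for a constant $c_0>0$. With $\lambda=(N+1)/c_0$, inequality \eqref{lin-set} gives $\omega_1^x(F)\ge e^{-\lambda}$. The theorem follows from (d).
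\end{proof}

\appendix
\section{Proof of Lemma \ref{basic}}\label{app-A}
Join $x\in\Omega\cap8B$ to $a_B$ by a uniform curve. The curve stays in $10\kappa B$, and it is covered by a Harnack chain of at most $N\log(Nr/\delta(x))$ balls in $\Omega\cap20\kappa B$. This proves the logarithmic bound in \eqref{b1} on all of $\Omega\cap8B$.

The boundary of a uniform domain is porous, so $\int_{\Omega\cap8B}(r/\delta)^t\,dx\le Nr^d$ for some $t=t(d,\kappa)>0$. This implies \eqref{b2}. Combined with the logarithmic bound, it also gives $\int_{8B}u^q\,dx\le Nm^qr^d$ for a small $q>0$. The local maximum principle for subsolutions holds with every positive exponent \cite[Chapter 3]{HKM}, so $u\le Nm$ in $4B$. Caccioppoli's inequality gives the first bound in \eqref{b3}. The second follows by inserting a cutoff function for $2B\subset3B$ in the definition of $\mu$.

It remains to prove \eqref{b4}. Let $H$ solve $\dv\cA(x,DH)=0$ in $B$ with $H-u\in W^{1,p}_0(B)$. Then $u\le H\le Nm$ and
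\[
\int_B|DH|^p\,dx\le N\int_B|Du|^p\,dx\le Nm^pr^{d-p}.
\]
There is a point in $\frac12B$ where $u\ge m/N$. Hence $H\ge m/N$ in $\frac12B$ by Harnack's inequality. On the other hand, $p$-thickness gives $\sup_{sB}u\le Ns^\beta m$ for $s\in(0,1)$ and some $\beta>0$ \cite[Chapter 6]{HKM}. So $H-u\ge m/N$ on $sB$ for a fixed small $s$, and Poincar\'e's inequality yields
\[
\int_B|D(H-u)|^p\,dx\ge m^pr^{d-p}/N .
\]
The same lower bound holds for $\int_BS(DH,Du)\,dx$. For $p\ge2$ this is immediate. For $p<2$ it follows from H\"older's inequality and the upper bounds for $DH$ and $Du$. Finally,
\[
\nu\int_BS(DH,Du)\,dx\le-\int_B\cA(x,Du)\cdot D(H-u)\,dx\le Nm\,\mu(B).
\]
In the last step we approximated $H-u$ by functions in $C_0^\infty(B)$ with values in $[0,Nm]$. This proves \eqref{b4}.

\section{Proof of Lemma \ref{flat}}\label{app-B}
For $x\in\Omega$, write $\delta=\delta(x)$ and let $T_x=(\Gamma\cap B_{2\delta}(x))\times(8\delta,16\delta)$. We define $\mathfrak a(x)^2$ as the average over $T_x$, with respect to $d\sigma(y)\,dt/t$, of
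\[
\sum_{j\ge0}2^{-j}\alpha(y,2^jt)^2 .
\]
The measure of $T_x$ is comparable to $\delta^k$. For given $(y,t)$, the points $x$ with $(y,t)\in T_x$ fill a set of volume at most $Nt^d$. Hence Fubini's theorem, \eqref{tolsa} and the bound $\alpha\le N$ give
\[
\begin{split}
\int_{B_r(z)}\mathfrak a^2\delta^{k-d}\,dx
&\le N\sum_{j\ge0}2^{-j}\int_0^{16r}\int_{\Gamma\cap B_{3r}(z)}\alpha(y,2^jt)^2\,d\sigma(y)\frac{dt}{t}\\
&\le N\sum_{j\ge0}2^{-j}(1+j)\,r^k .
\end{split}
\]
This is \eqref{a-carl}.

Now let $\mathfrak a(x)<\epsilon_0$. Choose $(y,t)\in T_x$ at which the sum above does not exceed its average. Put $r_j=2^jt$ and $\alpha_j=\alpha(y,r_j)$. Then $\alpha_0<\epsilon_0$ and $\sum_j2^{-j}\alpha_j\le2\mathfrak a(x)$.

\smallskip\noindent
{\bf Step 1: the flat measures.} Suppose that $\alpha_j\le\epsilon_0$, and let $\theta\cH^k|_L$ be within $2\epsilon_0$ of $\sigma$ in the distance $\varrho_{y,r_j}$. We test with $(r_j/8-|\cdot-y|)_+$ and with $(r_j-|\cdot-y|)_+$. For small $\epsilon_0$, this shows that $L$ meets $B_{r_j/8}(y)$ and that $\theta\approx1$. By compactness, the infimum $\alpha_j$ is attained by a measure $\lambda_j=\theta_j\cH^k|_{L_j}$ with these properties.

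We take $\lambda=\lambda_0$. Then $\dist(x,L_0)\le4\delta$. Testing with $(\delta-|\cdot-x|)_+$, which vanishes on $\Gamma$, gives $\dist(x,L_0)\ge\delta/2$ when $\epsilon_0$ is small.

\smallskip\noindent
{\bf Step 2: comparison across scales.} We claim that
\begin{equation}\label{scales}
\varrho_{y,r_l}(\sigma,\lambda_0)\le N\sum_{j\le l}\alpha_j\qquad(l\ge0).
\end{equation}
The left side is always at most $N$, so we may assume that $\alpha_j\le\epsilon_0$ for all $j\le l$. For $j<l$, put $\beta_j=\alpha_j+\alpha_{j+1}$. Then $\varrho_{y,r_j}(\lambda_j,\lambda_{j+1})\le N\beta_j$.

We test with $\dist(\cdot,L_{j+1})$ multiplied by a cutoff function for $B_{r_j/2}(y)\subset B_{r_j}(y)$. This shows that the mean of $\dist(\cdot,L_{j+1})$ over $L_j\cap B_{r_j/2}(y)$ is at most $N\beta_jr_j$. Since this distance is the norm of an affine map, we obtain
\[
\dist(z,L_{j+1})\le N\beta_j(r_j+|z-y|)\qquad(z\in L_j).
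\]
So there is an isometry $J$ of $L_j$ onto $L_{j+1}$ with $|Jz-z|\le N\beta_j(r_j+|z-y|)$. A change of variables by $J$ gives
\[
\varrho_{y,R}(\cH^k|_{L_j},\cH^k|_{L_{j+1}})\le N\beta_j\qquad\text{for all }R\ge r_j .
\]
Taking $R=r_j$ and testing with $(r_j-|\cdot-y|)_+$, we deduce $|\theta_j-\theta_{j+1}|\le N\beta_j$. Hence $\varrho_{y,r_l}(\lambda_j,\lambda_{j+1})\le N\beta_j$, and \eqref{scales} follows from the triangle inequality.

\smallskip\noindent
{\bf Step 3: the kernel estimate.} The supports of $\sigma$ and $\lambda_0$ avoid $B_{\delta/2}(x)$. Using a cutoff near $x$ and a dyadic partition of unity centered at $y$, we write $\cK(x-\cdot)=\sum_{l\ge0}\phi_l$ on these supports. Here $\phi_l$ vanishes outside $B_{r_l}(y)$ and has Lipschitz constant at most $N(\cK)r_l^{-k-s-1}$. By \eqref{scales} and $s\ge1$,
\[
|\cK*(\sigma-\lambda_0)(x)|\le N\sum_{l\ge0}r_l^{-s}\sum_{j\le l}\alpha_j\le N\delta^{-s}\sum_{j\ge0}2^{-j}\alpha_j\le N\delta^{-s}\mathfrak a(x).
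\]
This proves \eqref{kernel}.

\end{document}
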